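\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\eps}{\varepsilon}

\title{Consistent Estimation of Optimal Values\\
in High-Dimensional Stochastic Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a linear program in standard form with $m$ constraints whose right-hand side is known only through data, in the regime where the data do not suffice to estimate the right-hand side. The empirical optimal value is then inconsistent in general. We prove that the optimal value can nevertheless be estimated consistently. This holds uniformly over all programs that have a bounded dual solution and a nonnegative constraint matrix with boundedly many nonzero entries per column. It suffices to observe each entry of the right-hand side once, with additive noise of any known law, or to draw $o(m)$ samples from it. With $O(\log m)$ nonzero entries per column, order $m$ samples can be necessary.

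In particular, for every bounded cost on $N$ points, the optimal transport value can be estimated from $o(N)$ samples, and the same is true for multimarginal transport. This was known for the total variation distance, where the threshold is $N/\log N$. We also prove that this threshold does not carry over to general costs: no fixed power of $\log N$ can be saved.
\end{abstract}

\noindent\textbf{\textit{Keywords}} Functional estimation, Linear programming, Minimax risk, Optimal transport, Sparsification

\noindent\textbf{\textit{MSC subject classification}} Primary: 62C20, 90C15, 90C05. Secondary: 49Q22, 05C65

\section{Introduction}

Linear programs that arise in practice tend to be large, and their coefficients tend to be estimated. We consider the standard form
\begin{equation}\label{P}\tag{$\mathrm P_b$}
\min_{x\in\R^d}\ c^Tx\qquad\text{s.t.}\qquad Ax=b,\quad x\ge0,
\end{equation}
where $A\in\R^{m\times d}$, together with its dual
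\begin{equation}\label{D}\tag{$\mathrm D_b$}
\max_{\lambda\in\R^m}\ b^T\lambda\qquad\text{s.t.}\qquad A^T\lambda\le c,
\end{equation}
and write $v(b)$ for their common optimal value. The pair $(A,c)$ is known, while $b$ has to be inferred from data.

For a fixed program and a growing amount of data, this problem is well understood. \citet{KMZ} start from an estimator with $r_n(b_n-b)\to G$ in distribution. They derive limit laws for the empirical optimal solution that allow for degeneracy, and they show that
\begin{equation}\label{eq:kmz}
r_n\big(v(b_n)-v(b)\big)\xrightarrow{D}\max_{\lambda\text{ optimal for }(\mathrm D_b)}G^T\lambda .
\end{equation}
Related limit laws for optimal values are due to \citet{Shapiro} and \citet{SM}. \citet{LBN1,LBN2} construct confidence sets and asymptotically unbiased estimators of the solution. All of these results keep $m$ fixed. For large $m$, the maximum in \eqref{eq:kmz} is a serious source of bias. If $b$ is a probability vector and $b_n$ is the empirical measure of $n$ draws, the mean of the limit can be of order $\sqrt m$. In the worst case, $v(b_n)$ is consistent only when $n/m\to\infty$, which is also what it takes to learn $b$ in $\ell^1$.

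This raises the question whether one has to learn $b$ in order to know $v(b)$. For functionals that are sums over coordinates, the answer is known to be no \citep{LNS,CL,WY,HO}. The best known example is the total variation distance between two distributions on $N$ points, which can be estimated consistently as soon as $n$ is of larger order than $N/\log N$ \citep{VV,JHW}. These methods approximate the contribution of each coordinate by a polynomial. A linear program couples its coordinates, possibly through long chains of constraints, so that no such decomposition is available.

Our main results, Theorems \ref{thm:add} and \ref{thm:sample}, show that the answer is still no for every program with nonnegative sparse columns and a bounded dual solution. In the sampling model,
\[
\sup_{A,c}\ \inf_{\hat v}\ \sup_b\ \E\,|\hat v-v(b)|\longrightarrow0\qquad\text{for some } n=o(m).
\]
We assume nothing about the number of variables, the number of nonzero entries in a row, uniqueness or degeneracy. Some sparsity of the columns is necessary (Proposition \ref{prop:dense}).

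The proof combines two kinds of approximation. When every dual variable occurs in at most $D$ constraints, the optimal value is nearly a sum of local functions of $b$, a fact familiar from distributed computing \citep{KMW}. It can then be estimated with small bias, at the price of a variance that grows very quickly with $D$. A general dual feasible set can be covered by sets of this bounded-degree kind, by the sparsification lemma of \citet{IPZ}. That lemma is a relative of the container method \citep{KW,BMS,ST}, which has also been used in property testing \citep{BS}. The resulting cover is far too large for a union bound against such a variance. Our key step, Theorem \ref{thm:cover}, makes the cover as small as we please \emph{in terms of $D$}, at the cost of a small approximation error. It is a pigeonhole argument over scales, in the spirit of the strong regularity lemma of \citet{AFKS}.

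Our main application is \emph{optimal transport} between two distributions on $N$ points. \citet{NWR} asked whether the gain over the empirical estimator that is known for total variation extends to Wasserstein distances. Their work concerns a fixed Euclidean space and vanishing error, as does that of \citet{MNW} and \citet{KatoWang}; see \citet{HSM} for the empirical estimator on more general spaces. We treat the finite problem with an arbitrary cost matrix, which is the setting of \citet{KMZ}. Here the empirical estimator needs $n/N\to\infty$, and to our knowledge no estimator was known to be consistent for general costs when $n=O(N)$. Let $R_{n,N}$ be the minimax risk for the worst cost with values in $[0,1]$. Theorems \ref{thm:OTupper} and \ref{thm:OTlower} give
\begin{align*}
R_{n,N}&\le C(\log^*N)^{-1/6} &&\text{if } n\ge CN(\log^*N)^{-1/6},\\
R_{n,N}&\ge c_0\min\Big\{1,\frac{\log(N/n)}{\log\log N}\Big\}^{C_0}&&\text{if } n\le c_0N,
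\end{align*}
where $\log^*N$ is the number of logarithms needed to bring $N$ below one. Thus the sample size needed for consistency is $o(N)$, but at least $N/(\log N)^{o(1)}$. There is a gain for every cost, and total variation is not the hardest case. We do not determine the exact order between these bounds, and our estimator is not computationally efficient.

The paper is organized as follows. Section \ref{sec:prelim} fixes the assumptions and collects two tools. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}. Section \ref{sec:ass} discusses the assumptions. Section \ref{sec:OT} is devoted to optimal transport, with the longer proofs deferred to Appendix \ref{app}.

\section{Preliminaries and Assumptions}\label{sec:prelim}

\textbf{Linear programs and duality.} Throughout, $k\ge1$ is a fixed integer. Our assumption on the constraint matrix is the following.
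\begin{equation}\label{A1}\tag{\textbf{A1}}
\textit{Each column of $A$ is nonnegative and has at most $k$ nonzero entries.}
\end{equation}
No rank condition is needed. The second assumption fixes the scale of the problem.
\begin{equation}\label{A2}\tag{\textbf{A2}}
\textit{The vector $b$ is nonnegative, and \eqref{D} has an optimal solution in $[-1,1]^m$.}
\end{equation}
Let $\mathcal B(A,c)$ be the set of all $b$ that satisfy \eqref{A2}. Let $\mathcal L_{m,k}$ be the set of pairs $(A,c)$ with $m$ rows and any number of columns for which \eqref{A1} holds and $\mathcal B(A,c)\ne\emptyset$.

A \emph{packing set} on a finite set $V$ is a subset $Y\subseteq[0,1]^V$ cut out by finitely many inequalities $a^Ty\le\beta$, where $\beta\ge0$ and $a\ge0$ has at most $k$ nonzero entries. Such a set contains $0$. It is also \emph{down-closed}, meaning that $0\le y'\le y\in Y$ implies $y'\in Y$. For nonempty compact $Y\subseteq[0,1]^V$ put
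\[
F_Y(w)=\max_{y\in Y}w^Ty,\qquad\text{so that}\qquad |F_Y(w)-F_Y(w')|\le\|w-w'\|_1 .
\]
If $(A,c)\in\mathcal L_{m,k}$, then $-\mathbf 1$ is dual feasible. Hence $Y=\{y\in[0,1]^m: A^T(2y-\mathbf 1)\le c\}$ is a packing set, and
\begin{equation}\label{eq:vF}
v(b)=2F_Y(b)-\mathbf 1^Tb,\qquad b\in\mathcal B(A,c).
\end{equation}

\medskip\noindent\textbf{Stochastic setting.} We consider two ways of observing $b$.
\begin{itemize}
\item[(\textbf{B1})] We have $b\in[0,M]^m$ and observe $Z_i=b_i+\xi_i$ for $i\le m$. The $\xi_i$ are i.i.d.\ with a known law that does not depend on $m$.
\item[(\textbf{B2})] The vector $b$ is a probability vector, and we observe $n$ independent draws from it.
\end{itemize}
The corresponding minimax risks are
\[
R^{\mathrm{add}}(A,c)=\inf_{\hat v}\sup_b\frac1m\,\E|\hat v-v(b)|,\qquad
R_n(A,c)=\inf_{\hat v}\sup_b\E|\hat v-v(b)|.
\]
The suprema run over those $b\in\mathcal B(A,c)$ that are admitted by (\textbf{B1}) and (\textbf{B2}), respectively. Estimators may depend on $(A,c)$. They may also be randomized, which by Jensen's inequality does not change the risk. The noise enters our proofs only through the following standard deconvolution property.

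\begin{lem}\label{lem:deconv}
Let $(P_x)_{x\in\mathcal X}$ be one of the following families:
\begin{itemize}
\item[(i)] the laws of $x+\xi_1$, with $\mathcal X=[0,M]$;
\item[(ii)] the Poisson laws with mean $\ell x$, with $\ell>0$ fixed and $\mathcal X=[0,\infty)$.
\end{itemize}
For every continuous $\phi:[0,M]\to\R$ and every $\delta>0$ there is a bounded measurable $\psi$ such that $|\int\psi\,dP_x-\phi(x\wedge M)|\le\delta$ for all $x\in\mathcal X$.
\end{lem}

\begin{proof}
Let $Z\sim P_x$. In case (i), the characteristic function $\chi$ of $\xi_1$ has no zero in some interval $[-t_0,t_0]$. For $t$ in this interval, $e^{itZ}/\chi(t)$ is bounded and has mean $e^{itx}$. These functions of $x$ span a dense subspace of the continuous functions on $[0,M]$. Indeed, a measure that annihilates them has an entire Fourier transform that vanishes on an interval. It remains to take real parts.

In case (ii), $\phi(x\wedge M)$ is a continuous function of $e^{-\ell x}\in[0,1]$, so it is uniformly approximated by its Bernstein polynomials in that variable. It therefore suffices to treat $e^{-j\ell x}$ for integers $j\ge1$. With $\rho=(j-1)/(j+1)$, the generating function of the Laguerre polynomials $L_i$ gives
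\[
e^{-j\ell x}=(1-\rho)\sum_{i\ge0}\rho^i\,e^{-\ell x}L_i(2\ell x).
\]
The series converges uniformly, by the classical bound $|L_i(z)|\le e^{z/2}$ for $z\ge0$. Finally, $e^{-\ell x}L_i(2\ell x)$ is the mean of $\binom iZ(-2)^Z$, which is bounded by $3^i$ in absolute value.
\end{proof}

\noindent\textbf{Hypergraphs.} A \emph{hypergraph} is a family of nonempty subsets of a finite vertex set, called edges, each with at most $k$ elements. The degree of a vertex is the number of edges containing it. A set is \emph{independent} if it contains no edge, and \emph{dependent} otherwise. A hypergraph $H'$ on the same vertices \emph{refines} $H$ if every independent set of $H'$ is independent in $H$. We use the following theorem. It is stated in the original for hitting sets, which are the complements of independent sets.

\begin{thm}[Sparsification lemma; \citealp{IPZ}, Theorem 1]\label{thm:IPZ}
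For every $\zeta>0$ there is $\Delta(k,\zeta)\ge1$ with the following property. Every hypergraph $H$ on $p$ vertices has a list of at most $e^{\zeta p}$ refinements, each with at most $\Delta(k,\zeta)p$ edges, such that every independent set of $H$ is independent in at least one of them.
\end{thm}

\section{Main Results}\label{sec:main}

\subsection{Consistent Estimation of the Optimal Value}

Under (\textbf{B1}) the noise in each coordinate is at least as large as the signal, and it does not shrink. The optimal value can be recovered all the same.

\begin{thm}\label{thm:add}
For every $k$, every $M$ and every law of the noise,
\[
\lim_{m\to\infty}\ \sup_{(A,c)\in\mathcal L_{m,k}}R^{\mathrm{add}}(A,c)=0 .
\]
\end{thm}

In the sampling model the entries of $b$ may have very different sizes. The sample in the next theorem misses almost all of the $m$ coordinates.

\begin{thm}\label{thm:sample}
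For every $k$ there is a sequence $n_m=o(m)$ such that
\[
\lim_{m\to\infty}\ \sup_{(A,c)\in\mathcal L_{m,k}}R_{n_m}(A,c)=0 .
\]
\end{thm}

\subsection{Local Approximation of the Dual Feasible Set}

Both theorems rest on a deterministic statement about packing sets.

\begin{defn}
A set $K\subseteq[0,1]^V$ is \emph{$D$-local} if
\[
K=\{y\in[0,1]^V: y_S\in K_S\text{ for all }S\in\mathcal S\},
\]
where each $S\in\mathcal S$ is a subset of $V$ with at most $k$ elements, each $u\in V$ lies in at most $D$ members of $\mathcal S$, and each $K_S\subseteq[0,1]^S$ is nonempty, closed, convex and down-closed.
\end{defn}

\begin{thm}\label{thm:cover}
Let $\eps>0$ and let $\eta:\N\to(0,\infty)$ be any function. There are integers $L$ and $D_1,\dots,D_L$, depending only on $k$, $\eps$ and $\eta$, with the following property. For every packing set $Y$ on $m$ coordinates there are families $\mathcal C_1,\dots,\mathcal C_L$ of subsets of $Y$ such that
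\begin{itemize}
\item[(i)] every member of $\mathcal C_t$ is $D_t$-local, and $|\mathcal C_t|\le e^{\eta(D_t)m}$;
\item[(ii)] every $y\in Y$ is within $\ell^1$ distance $\eps m$ of some member of $\mathcal C_1\cup\dots\cup\mathcal C_L$.
\end{itemize}
\end{thm}

The order of the quantifiers is what matters here. In Theorem \ref{thm:IPZ} one first chooses the length of the list and then has to accept a degree that depends on it. In Theorem \ref{thm:cover} the function $\eta$ may decay arbitrarily fast in the degree.

\section{Proofs for the Main Results}\label{sec:proofs}

\subsection{Preliminary Steps}

\subsubsection{Chains of Sparse Hypergraphs}

Fix a sequence $\Delta_1,\Delta_2,\dots\ge1$. A \emph{chain of length $L$} consists of hypergraphs $H_1,\dots,H_L$ on the same $p$ vertices, such that $H_t$ has at most $\Delta_tp$ edges and $H_t$ refines $H_{t+1}$. We show that a long chain is almost stationary somewhere, however fast $\Delta_t$ grows.

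\begin{lem}\label{lem:chain}
Let $r\ge0$ be an integer, let $\eps>0$, and let $f:\N\to\N$ satisfy $f(t)>t$. There is an $L$, independent of $p$, with the following property. For every chain of length $L$ there are an index $t$ with $f(t)\le L$ and a set $B$ of at most $\eps p$ vertices, such that every set of at most $r$ vertices that avoids $B$ and is dependent in $H_t$ is also dependent in $H_{f(t)}$.
\end{lem}

\begin{proof}
We use induction on $r$. For $r=0$ take $t=1$, $L=f(1)$ and $B=\emptyset$.

Let $r\ge1$. Put $J(t)=\lceil2\Delta_t/\eps\rceil$, and let $g(t)$ be the result of applying $f$ to $t$ exactly $J(t)$ times. Take the $L$ that the induction hypothesis provides for $(r-1,\eps/2,g)$. Given a chain, let $t_0$ and $B_0$ be the index and the set that it provides. Define $t_{j+1}=f(t_j)$ for $j<J(t_0)$, so that all $t_j$ lie between $t_0$ and $g(t_0)\le L$.

Let $Q_j$ be the set of edges of $H_{t_0}$ that are dependent in $H_{t_j}$. These sets decrease with $j$, and $|Q_0|\le\Delta_{t_0}p$. Hence $|Q_j\setminus Q_{j+1}|\le\eps p/2$ for some $j<J(t_0)$. Let $B$ consist of $B_0$ and one vertex from each member of $Q_j\setminus Q_{j+1}$.

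We claim that $t=t_j$ works. Let $S$ avoid $B$, have at most $r$ elements and be dependent in $H_{t_j}$. Then $S$ contains an edge $e$ of $H_{t_0}$. If $|e|<r$, then $e$ is dependent in $H_{g(t_0)}$ by the choice of $B_0$, and therefore in $H_{t_{j+1}}$. If $|e|=r$, then $e=S\in Q_j$. Since $e$ avoids $B$, it lies in $Q_{j+1}$. In both cases $S$ is dependent in $H_{t_{j+1}}$.
\end{proof}

\subsubsection{Few Refinements of Small Degree}

\begin{lem}\label{lem:strong}
Let $\eps>0$ and $\eta:\N\to(0,\infty)$. There are integers $L$ and $D_1,\dots,D_L$, depending only on $k$, $\eps$ and $\eta$, such that every hypergraph $H$ on $p$ vertices has families $\mathcal H_1,\dots,\mathcal H_L$ of refinements with the following properties.
\begin{itemize}
\item[(i)] Every member of $\mathcal H_t$ has maximal degree at most $D_t$, and $|\mathcal H_t|\le e^{\eta(D_t)p}$.
\item[(ii)] Every independent set of $H$ becomes independent in some member of some $\mathcal H_t$ after at most $\eps p$ of its elements are removed.
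\end{itemize}
\end{lem}

\begin{proof}
Starting from $\zeta_1=1$, define
\begin{equation}\label{eq:rec}
\Delta_t=\Delta(k,\zeta_t),\qquad D_t=\lceil2k\Delta_t/\eps\rceil,\qquad
\zeta_{t+1}=\tfrac12\min\{\zeta_t,\eta(D_t)\}.
\end{equation}
Let $L$ be given by Lemma \ref{lem:chain} with $r=k$, accuracy $\eps/2$ and $f(t)=t+1$.

We build a tree of hypergraphs whose root $H$ is on level $L+1$. For $t=L,\dots,1$, the children of a node on level $t+1$ lie on level $t$, and they are the refinements given by Theorem \ref{thm:IPZ} with $\zeta=\zeta_t$. The number of nodes on level $t+1$ is at most
\[
\exp\Big(p\sum_{s>t}\zeta_s\Big)\le e^{2\zeta_{t+1}p}\le e^{\eta(D_t)p}.
\]

Call a node $H'$ on level $t+1$ \emph{stable} if there are a child $H''$ and a set $B$ of at most $\eps p/2$ vertices, such that every independent set of $H'$ that avoids $B$ is independent in $H''$. For each stable node fix \emph{one} such pair $(H'',B)$. Enlarge $B$ by the vertices of degree greater than $D_t$ in $H''$, of which there are at most $k\Delta_tp/D_t\le\eps p/2$. Put into $\mathcal H_t$ the hypergraph that consists of the singletons of $B$ and the edges of $H''$ that avoid $B$. Its independent sets are exactly the independent sets of $H''$ that avoid $B$. So it refines $H$, and (i) holds.

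Now let $I$ be independent in $H$. There is a path from the root to level $1$ along which $I$ stays independent, and its nodes on levels $1,\dots,L$ form a chain. Dependence is always witnessed by at most $k$ vertices, so Lemma \ref{lem:chain} shows that some node $H'$ on this path is stable. If $B$ is the set fixed for $H'$, then $I\setminus B$ is independent in the hypergraph constructed from $H'$. This proves (ii).
\end{proof}

\subsubsection{Estimation over a Local Set}

Let $M$ be a positive integer and let $(P_x)$ be one of the families in Lemma \ref{lem:deconv}. Suppose that $|V|=m$, that $x\in\mathcal X^V$ is unknown, and that we observe independent variables $Z_u\sim P_{x_u}$ for $u\in V$. We write $x\wedge M$ for the vector with entries $x_u\wedge M$.

\begin{lem}\label{lem:local}
Let $\eps>0$ and $D\in\N$. There is $\Gamma(D)<\infty$, depending only on $D$, $k$, $M$, $\eps$ and $(P_x)$, such that every $D$-local set $K$ admits an estimator $\hat F_K$ with
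\[
\PR\big(|\hat F_K-F_K(x\wedge M)|>\eps m\big)\le2e^{-m/\Gamma(D)}\qquad\text{for all }x\in\mathcal X^V.
\]
\end{lem}

\begin{proof}
\emph{An exact penalty.} For $w\in[0,M]^V$ and $y\in[0,1]^V$ put
\[
\Psi_w(y)=w^Ty-M\sqrt k\sum_{S\in\mathcal S}\|y_S-z^S\|_2,
\]
where $z^S$ is the Euclidean projection of $y_S$ onto $K_S$. This is a concave function of $y$. Given $y$, let $y'_u$ be the minimum of $y_u$ and all $z^S_u$ with $S\ni u$. Then $y'\in K$, because each $K_S$ is down-closed. Moreover $\|y-y'\|_1\le\sum_S\|y_S-z^S\|_1$, so that $w^Ty'\ge\Psi_w(y)$. It follows that the maximum of $\Psi_w$ over $[0,1]^V$ equals $F_K(w)$.

\emph{Locality.} A supergradient of $\Psi_w$ at $y$ is
\[
w-M\sqrt k\sum_S\frac{y_S-z^S}{\|y_S-z^S\|_2},
\]
where terms with $y_S=z^S$ are omitted. Its entries are bounded by $G=M(1+kD)$. Starting from $y^0=0$, move along this supergradient with step size $h=1/(G\sqrt T)$ and clip each coordinate to $[0,1]$. If $y^*$ is a maximizer, the iterates satisfy
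\[
\|y^{t+1}-y^*\|_2^2\le\|y^t-y^*\|_2^2-2h\big(F_K(w)-\Psi_w(y^t)\big)+h^2G^2m .
\]
Summing over $t<T$ with $T=\lceil(4G/\eps)^2\rceil$ gives
\begin{equation}\label{eq:grad}
0\le F_K(w)-\frac1T\sum_{t<T}\Psi_w(y^t)\le\frac{Gm}{\sqrt T}\le\frac{\eps m}4 .
\end{equation}
Call two coordinates adjacent if some $S\in\mathcal S$ contains both. Then $y^t_u$ depends only on the entries of $w$ within distance $t$ of $u$. Assign each penalty term to one element of its set $S$. The average in \eqref{eq:grad} then takes the form $\sum_ug_u(w)$, where $|g_u|\le G$ and $g_u$ depends only on the entries of $w$ in the ball $V_u$ of radius $T$ around $u$. With $R=(kD+1)^T$, each ball has at most $R$ elements, and each coordinate lies in at most $R$ balls.

\emph{Deconvolution.} Let $q=\lceil4/\eps\rceil$, and let $\phi_0,\dots,\phi_{qM}$ be the piecewise linear hat functions of the grid $\{0,1/q,\dots,M\}$. Let $\tilde w$ have independent entries with $\PR(\tilde w_u=j/q)=\phi_j(x_u\wedge M)$. Since $|\tilde w_u-x_u\wedge M|\le1/q$, \eqref{eq:grad} yields
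\[
\Big|\sum_u\E g_u(\tilde w)-F_K(x\wedge M)\Big|\le\eps m/2 .
\]
Define $\delta>0$ by $G((1+\delta)^R-1)=\eps/4$. By Lemma \ref{lem:deconv} there are bounded functions $\psi_j$ with $\sum_j|\int\psi_j\,dP_z-\phi_j(z\wedge M)|\le\delta$ for all $z\in\mathcal X$. Put
\[
\hat g_u=\sum_{j\in\{0,\dots,qM\}^{V_u}}g_u(j/q)\prod_{u'\in V_u}\psi_{j_{u'}}(Z_{u'}),\qquad
\hat F_K=\sum_u\hat g_u .
\]
By independence, $|\E\hat g_u-\E g_u(\tilde w)|\le G((1+\delta)^R-1)=\eps/4$. The bias of $\hat F_K$ is therefore at most $3\eps m/4$.

Let $\Lambda=1+\sum_j\|\psi_j\|_\infty$. Changing one observation changes $\hat F_K$ by at most $2RG\Lambda^R$. The bounded differences inequality \citep{McD} now gives the claim with $\Gamma(D)=32(RG\Lambda^R/\eps)^2$.
\end{proof}

\subsection{Proofs for Main Results}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
We encode $Y$ by a hypergraph, apply Lemma \ref{lem:strong}, and then restore convexity.

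\emph{Encoding.} Let $q=\lceil2/\eps\rceil$ and $[q]=\{1,\dots,q\}$. For $I\subseteq V\times[q]$ define $y^I_u=\max\{j/q:(u,j)\in I\}$, with $\max\emptyset=0$. Let $H$ be the hypergraph on $V\times[q]$ whose edges are the sets $e$ with $|e|\le k$ and $y^e\notin Y$. Then
\begin{equation}\label{eq:enc}
I\text{ is independent in }H\iff y^I\in Y .
\end{equation}
Indeed, if $y^I\in Y$, then $I$ contains no edge because $Y$ is down-closed. If $y^I$ violates one of the inequalities of $Y$, then the highest elements of $I$ above the support of that inequality form an edge.

\emph{Convexification.} Let $H'$ be a refinement of $H$ with maximal degree at most $D$. Join distinct $u,u'\in V$ if some edge of $H'$ meets both $\{u\}\times[q]$ and $\{u'\}\times[q]$. This graph has degree at most $kqD$. Let $\mathcal S$ be the family of its connected vertex sets with at most $k$ elements. Each $u$ lies in at most $D^*=(k^2qD+1)^k$ of them. For $S\in\mathcal S$, let $K_S$ be the set of points of $[0,1]^S$ that are dominated by a convex combination of vectors $y^I$, where $I\subseteq S\times[q]$ is independent in $H'$. These sets define a $D^*$-local set $K(H')$. It contains $y^I$ for every independent set $I$ of $H'$.

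We claim that $K(H')\subseteq Y$. Let $y\in K(H')$ and let $a^Ty\le\beta$ be one of the inequalities of $Y$. The graph induced on the support of $a$ has connected components $S_1,\dots,S_l\in\mathcal S$. For each $i$ there is a random set $I_i\subseteq S_i\times[q]$, independent in $H'$, with $y\le\E y^{I_i}$ on $S_i$. An edge of $H'$ cannot meet two different sets $S_i\times[q]$ while being contained in their union over $i$. So $I=\bigcup_iI_i$ is independent in $H'$, and hence in $H$. By \eqref{eq:enc}, $a^Ty\le\E\,a^Ty^I\le\beta$.

\emph{Conclusion.} Apply Lemma \ref{lem:strong} to $H$, with $p=qm$, accuracy $\eps/(2q)$ and the function $D\mapsto\eta(D^*)/q$. Put $\mathcal C_t=\{K(H'):H'\in\mathcal H_t\}$. Then (i) holds with the integers $D_t^*$.

Given $y\in Y$, the set $I=\{(u,j):j/q\le y_u\}$ is independent in $H$, and $\|y-y^I\|_1\le\eps m/2$. Removing at most $\eps m/2$ elements gives a set $I'$ that is independent in some $H'\in\mathcal H_t$. Then $y^{I'}\in K(H')$ and $\|y^I-y^{I'}\|_1\le\eps m/2$, which proves (ii).
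\end{proof}

Theorem \ref{thm:cover} allows us to remove the locality assumption from Lemma \ref{lem:local}.

\begin{prop}\label{prop:core}
In the setting of Lemma \ref{lem:local}, every packing set $Y$ admits an estimator $\hat F_Y$ with
\[
\PR\big(|\hat F_Y-F_Y(x\wedge M)|>2\eps m\big)\le Ce^{-m/C}\qquad\text{for all }x\in\mathcal X^V,
\]
where $C$ depends only on $k$, $M$, $\eps$ and $(P_x)$.
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:cover} with accuracy $\eps/M$ and $\eta(D)=1/(2\Gamma(D))$. Let $\hat F_Y=\max_K\hat F_K$, where $K$ runs over all members of the families $\mathcal C_t$. For $w\in[0,M]^V$ we have
\[
F_Y(w)-\eps m\le\max_KF_K(w)\le F_Y(w).
\]
The probability that some $\hat F_K$ errs by more than $\eps m$ is at most
\begin{equation}\label{eq:union}
\sum_{t\le L}e^{\eta(D_t)m}\cdot2e^{-m/\Gamma(D_t)}=2\sum_{t\le L}e^{-m/(2\Gamma(D_t))}.
\end{equation}
Neither $L$ nor the $D_t$ depend on $m$ or $Y$, so the claim follows.
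\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:add}]
We may assume that $M$ is an integer. In \eqref{eq:vF}, estimate $F_Y(b)$ and $\mathbf 1^Tb=F_{[0,1]^m}(b)$ by Proposition \ref{prop:core}. Clip the result to $[-Mm,Mm]$, an interval that contains $v(b)$. This gives $R^{\mathrm{add}}(A,c)\le6\eps+4MCe^{-m/C}$, and $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sample}]
Since $\mathbf 1^Tb=1$, it suffices by \eqref{eq:vF} to estimate $F_Y(b)\in[0,1]$. Fix $\alpha\in(0,1]$, let $n_1=\lceil\alpha m\rceil$, and suppose that we have two samples of size $n_1$.

The first sample is used to split the large entries of $b$, a device due to \citet{DK}. If $i$ occurs $T_i$ times in it, replace $i$ by $T_i+1$ copies, each of mass $b_i/(T_i+1)$. This gives a probability vector $b'$ on $m'=m+n_1\le2m$ coordinates. Let $Y'$ be the packing set obtained by imposing each inequality of $Y$ for every choice of one copy per coordinate. A point of $Y$ gives a point of $Y'$ by repetition, and a point of $Y'$ gives a point of $Y$ by taking the maximum over the copies. Hence $F_{Y'}(b')=F_Y(b)$.

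Since $T_i$ is binomial, $\E[b_i^2/(T_i+1)]\le b_i/(n_1+1)$. For $x=m'b'$ and any positive integer $M$ we obtain
\begin{equation}\label{eq:trunc}
\E\Big|\frac{F_{Y'}(x\wedge M)}{m'}-F_Y(b)\Big|\le\E\,\frac{\|x\|_2^2}{Mm'}\le\frac{m'}{M(n_1+1)}\le\frac2{\alpha M}.
\end{equation}

Now condition on the first sample. Choosing a copy uniformly at random turns the second sample into a sample from $b'$. We use a Poisson number of these draws, with mean $\alpha m'/4\le n_1/2$. That many are available except with probability $O(1/n_1)$. The resulting counts are independent and Poisson with means $\alpha x_u/4$. Apply Proposition \ref{prop:core} with $\ell=\alpha/4$, and clip $\hat F_{Y'}/m'$ to $[0,1]$. Together with \eqref{eq:trunc}, this gives
\begin{equation}\label{eq:final}
\tfrac12R_{2n_1}(A,c)\le\frac2{\alpha M}+2\eps+Ce^{-m/C}+O(1/n_1).
\end{equation}
Let first $m\to\infty$, and then $M\to\infty$ and $\eps\to0$. We find that $\sup_{(A,c)}R_{2\lceil\alpha m\rceil}(A,c)\to0$ for every fixed $\alpha$. The same then holds along a sequence $\alpha_m$ that tends to zero slowly enough.
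\end{proof}

\section{On the Assumptions}\label{sec:ass}

\textbf{Boundedness assumption.} Multiplying $c$ by a positive constant multiplies the value and the dual solutions by that constant. Some normalization is therefore unavoidable, and any fixed bound can replace $1$ in \eqref{A2}. The assumption holds for all packing programs $\max\{w^Tx:A'x\le b,\ x\ge0\}$ in which $w$ has entries in $[0,1]$ and $A'$ is a $0/1$ matrix without zero columns. To see this, take $A=(A',\mathrm{Id})$ and $c=(-w,0)$, and truncate a dual solution from below at $-1$. Fractional matching in hypergraphs of bounded rank is an example.

\medskip\noindent\textbf{Sparsity assumption.} Theorem \ref{thm:sample} fails when $k$ grows logarithmically with $m$.

\begin{prop}\label{prop:dense}
For all large $m$ there are $k\le41\log m$ and $(A,c)\in\mathcal L_{m,k}$ such that $R_n(A,c)\ge1/40$ for all $n\le m/400$.
\end{prop}

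\begin{proof}
Let $l$ be the least even integer with $l\ge20\log m$, and let $J=\lfloor m/(2l)\rfloor$. A Hamming ball of radius $l/10$ has at most $2^{0.47l}$ points. By the Gilbert--Varshamov bound there is a linear code $\mathcal W\subseteq\{0,1\}^l$ of dimension $l/2$ whose dual has distance greater than $l/10$. By counting, some coset $\mathcal W'$ has distance greater than $l/10$ from $\mathcal W$. For a uniformly random word of either $\mathcal W$ or $\mathcal W'$, any $\lfloor l/10\rfloor$ letters are independent and uniform.

Form $J$ groups of coordinates, each indexed by $[l]\times\{0,1\}$. Identify a word $w$ with the indicator vector of $\{(i,w_i):i\le l\}$. Require the restriction of $\lambda$ to each group to be dominated by a convex combination of words of $\mathcal W$, and require $\lambda_i\le0$ on unused coordinates. This polyhedron is described by inequalities with nonnegative coefficients, each involving at most $2l$ variables. It defines $(A,c)$, and \eqref{A2} holds for all $b\ge0$.

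Choose one uniformly random word for each group, independently, and let $b$ be uniform on the resulting $Jl$ coordinates. If the words come from $\mathcal W$, then $v(b)=1$. If they come from $\mathcal W'$, then $v(b)\le9/10$. Put $j=\lfloor l/10\rfloor+1$. Given the groups in which the draws fall, the sample has the same law in both cases unless some group receives $j$ draws or more. This has probability at most $J(en/(jJ))^j\le Je^{-j}\le1/m$. The risk is therefore at least $\frac1{20}(1-1/m)$.
\end{proof}

\section{Optimal Transport}\label{sec:OT}

Let $r^1,\dots,r^k$ be probability vectors on $N$ points, and let $c:[N]^k\to[0,1]$ be a cost. The optimal transport value is
\[
\OT_c(r^1,\dots,r^k)=\min_{\pi\in\Pi(r^1,\dots,r^k)}\langle c,\pi\rangle,
\]
where $\Pi$ denotes the set of couplings. For $k=2$ we call the marginals $r$ and $s$. We observe $n$ independent draws from each marginal.

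The empirical value is not consistent when $n=O(N)$. For the cost $c_{ij}=\mathbf 1\{i\ne j\}$ and uniform $r=s$, the true value is zero, whereas $\E\,\OT_c(\hat r_n,s)\ge(1-1/N)^n$ for the empirical measure $\hat r_n$.

\subsection{Assumptions in View of Optimal Transport}

The constraint matrix has $m=kN$ rows, and each column has exactly $k$ ones and is zero otherwise. So \eqref{A1} holds.

For \eqref{A2}, take optimal dual potentials $f_1,\dots,f_k$ and replace each of them in turn by the largest function that keeps the solution feasible. The solution stays optimal, and each $f_j$ now has oscillation at most one. Shift the potentials by constants that sum to zero, so that $\min f_j=0$ for $j<k$. Then $f_j\in[0,1]$ for $j<k$, and $f_k\in[1-k,1]$. Hence \eqref{A2} holds for the cost $c/k$ and the probability vector $b=(r^1,\dots,r^k)/k$, and the value of this program is $\OT_c/k^2$. Finally, samples of size $n$ from the marginals yield a sample of size $n$ from $b$.

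\subsection{Sample Complexity of the Transport Value}

\begin{thm}\label{thm:OTupper}
For every $k\ge2$ there are $n_N=o(N)$ and $\eps_N\to0$ with the following property. For every cost $c:[N]^k\to[0,1]$ there is an estimator $\hat v$, based on $n_N$ draws from each marginal, such that
\[
\sup_{r^1,\dots,r^k}\E\,|\hat v-\OT_c(r^1,\dots,r^k)|\le\eps_N .
\]
For $k=2$, both $n_N/N$ and $\eps_N$ can be taken of order $(\log^*N)^{-1/6}$.
\end{thm}

The first assertion follows from Theorem \ref{thm:sample} and the preceding discussion. The rate is derived in Appendix \ref{app:rate}. The theorem covers the earth mover's distance on every $N$-point metric space of diameter at most one. The next result, proved in Appendix \ref{app:lower}, shows that the gain is necessarily very small.

\begin{thm}\label{thm:OTlower}
There are absolute constants $c_0,C_0>0$ such that the following holds for all large $N$ and all $n\le c_0N$. There are a cost $c:[N]^2\to\{0,1\}$ and a known marginal $s$ such that every estimator based on $n$ draws from $r$ satisfies
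\[
\sup_r\E\,|\hat v-\OT_c(r,s)|\ge c_0\min\Big\{1,\frac{\log(N/n)}{\log\log N}\Big\}^{C_0}.
\]
\end{thm}

For $n=N/(\log N)^\gamma$ with $0<\gamma<1$, the total variation distance can be estimated consistently, while this risk stays above $c_0\gamma^{C_0}$. The bound persists for metric costs, up to constants. Place $r$ and $s$ on two disjoint copies of $[N]$, with distance $(1+c_{ij})/2$ across the copies and distance $1$ within them. This is a metric, and the transport value becomes $(1+\OT_c(r,s))/2$.

\subsection{Functionals of Optimal Couplings}

With $o(N)$ draws the marginals cannot be learned in $\ell^1$, so neither can an optimal coupling. Its linear functionals remain accessible in the following sense. The choices $f_{ij}=\mathbf 1\{c_{ij}\le t\}$ and $f_{ij}=\mathbf 1\{i=j\}$ give the transport curve and the trace that were studied by \citet{KMZ}.

\begin{cor}
Fix $\delta\in(0,1]$. From $o(N)$ draws one can estimate both endpoints of the interval
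\[
\big\{\langle f,\pi\rangle:\pi\in\Pi(r,s),\ \langle c,\pi\rangle\le\OT_c(r,s)+\delta\big\}
\]
with a risk that tends to zero uniformly in $r$, $s$ and $c,f:[N]^2\to[0,1]$.
\end{cor}

\begin{proof}
By linear programming duality, the left endpoint is the maximum over $t\ge0$ of
\[
\OT_{f+tc}(r,s)-t\big(\OT_c(r,s)+\delta\big).
\]
This expression is nonnegative at $t=0$, at most $1-t\delta$, and $2$-Lipschitz in $t$. So it suffices to maximize over a grid of mesh $\sqrt{\eps_N}$ in $[0,1/\delta]$. Apply Theorem \ref{thm:OTupper}, after rescaling, to each of the costs involved, using the same sample throughout. The risk is $O(\sqrt{\eps_N}/\delta^2)$. For the right endpoint replace $f$ by $1-f$.
\end{proof}

\appendix
\section{Optimal Transport}\label{app}

\subsection{The Rate in Theorem \ref{thm:OTupper}}\label{app:rate}

For $k=2$ we replace Theorem \ref{thm:IPZ} by the procedure of \citet{KW}. Call a vertex \emph{forbidden} if its singleton is an edge. Let $I$ be independent and let $\Delta\in\N$. As long as the graph on the non-forbidden vertices has a vertex of degree greater than $\Delta$, take the first such vertex in a fixed order. If it is not in $I$, forbid it. If it is in $I$, record it and forbid its neighbours. At the end, discard all edges of size two that contain a forbidden vertex.

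The result is a refinement with at most $\Delta p$ edges in which $I$ is independent. It is determined by the set of recorded vertices, which has at most $p/\Delta$ elements. There are thus at most $(e\Delta)^{p/\Delta}$ results, and we may take $\Delta(2,\zeta)=O(\zeta^{-2})$ for $\zeta\le1$.

Along a path of the tree in Lemma \ref{lem:strong}, the sets of forbidden vertices are now nested. A node and its child have the same independent sets outside the newly forbidden vertices. So every path contains a stable node as soon as $L\ge2/\eps$, and Lemma \ref{lem:chain} is not needed. Theorem \ref{thm:cover} then holds with $L=O(\eps^{-2})$.

In the proof of Theorem \ref{thm:sample} take $\alpha=\eps$ and $M=\lceil\eps^{-2}\rceil$. Theorem \ref{thm:cover} is used there with accuracy $\eps/M$, so $L=O(\eps^{-6})$.

Next we bound $\Gamma(D)$. As a function of $e^{-\ell x}$, each $\phi_j(x\wedge M)$ is Lipschitz with constant $qe^{\ell M}/\ell$. In Lemma \ref{lem:deconv}(ii), the degree of the Bernstein polynomial is therefore polynomial in this constant and in $qM/\delta$. The Laguerre series can be truncated at an order that is polynomial in the same quantities, and $\Lambda$ is at most exponential in such a polynomial. The other constants in Lemma \ref{lem:local} are explicit. Hence $\Gamma(D)$ is bounded by a fixed number of iterated exponentials of $D+1/\eps$.

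By \eqref{eq:rec}, all the constants in \eqref{eq:union} are then bounded by a tower of exponentials of height $O(\eps^{-6})$. It follows that the right-hand side of \eqref{eq:final} is $O(\eps)$ once $\log^*m\ge C\eps^{-6}$. The sample size is $2\lceil\eps m\rceil$ with $m=2N$, which proves the claim.\qed

\subsection{Proof of Theorem \ref{thm:OTlower}}\label{app:lower}

We start from a moment matching construction of the usual kind \citep{WY}. We then repeatedly hide the hypothesis in many copies of the previous construction, in such a way that a few copies reveal nothing about it. This is a form of bounded indistinguishability \citep{BIVW}. Each round loses a constant factor in the separation of the two hypotheses, but it makes them much harder to tell apart. Below, $C$ denotes absolute constants.

Let $P$ be a finite partially ordered set. An \emph{up-set} is a subset, possibly empty, that contains all elements above any of its elements. For weights $\theta:P\to\R$ let $\Phi(\theta)=\max_U\sum_{u\in U}\theta(u)$, where $U$ runs over the up-sets. For the cost $c_{uu'}=\mathbf 1\{u\not\preceq u'\}$ we have the classical identity \citep{Str}
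\begin{equation}\label{eq:str}
\OT_c(r,s)=\Phi(r-s).
\end{equation}
Indeed, $c$ satisfies the triangle inequality, so the dual problem runs over increasing functions with values in $[0,1]$. These are mixtures of indicators of up-sets.

\medskip\noindent\textbf{Step 1: two laws.} Let $f$ be the probability density proportional to $(\sin(z/6)/z)^6$. Its Fourier transform vanishes outside $(-1,1)$. Hence $f(z)(1\pm\cos2z)$ are the densities of two symmetric random variables $X_\pm$, whose laws differ but whose characteristic functions agree on $[-1,1]$. Let $C_1=\max_\sigma\E X_\sigma^4$, which is finite.

The function $\beta\mapsto\E(X^2-\beta)^+$ determines the law of $X^2$, and $a\mapsto\E((X-a)^+)^2$ determines the law of $X$. We can therefore fix $\beta>0$ and $a\in\R$ such that
\begin{equation}\label{eq:differ}
\E(X_+^2-\beta)^+\ne\E(X_-^2-\beta)^+\qquad\text{and}\qquad\varsigma_+\ne\varsigma_-,
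\end{equation}
where $\varsigma_\sigma=\big(\E((X_\sigma-a)^+)^2\big)^{1/2}$.

\medskip\noindent\textbf{Step 2: blocks.} The construction depends on absolute constants $K\in\N$ and $\gamma\in(0,1/4)$, which are fixed in Step 3. It also depends on a number $h_0$ that exceeds a large absolute constant. Put $h_t=h_0^{(4/3)^t}$.

A \emph{block of level $t$} is a fixed partially ordered set with random weights, whose law depends on a \emph{state} $\sigma\in\{+,-\}$. It has $W_t$ minimal elements, called leaves. Let $\bar\Phi_t$ be its value $\Phi$ divided by $W_t$, and write
\[
\E_\pm\bar\Phi_t=\kappa_t\pm g_t .
\]
After a level has been constructed, we interchange the names of its two states if necessary, so that $0\le g_t\le\kappa_t$.

A block of level $0$ is a single leaf with weight $x-\beta$, where
\[
x=2q^2\big(1-\cos(X_\sigma/q)\big),\qquad q=\lceil h_0\rceil .
\]
We have $0\le x\le\min\{X_\sigma^2,4q^2\}$. By Step 1, the moments of $x$ up to order $q$ do not depend on $\sigma$. As $q\to\infty$ we have $x\to X_\sigma^2$. So \eqref{eq:differ} and dominated convergence show that $g_0$ is bounded below by a positive absolute constant.

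For a block of level $t+1$ put
\[
l=\lfloor\sqrt{h_t}/2\rfloor,\qquad T=1+\lceil C_1/(\gamma g_t)^2\rceil .
\]
Take the cube $Q=\{-1,1\}^{l^2}$ with its coordinatewise order, and give each of its points the weight $-TW_t\kappa_t$. Below each $u\in Q$ place $T$ separate blocks of level $t$, and take the transitive closure of the order. Thus $W_{t+1}=|Q|TW_t$. In state $\sigma$, draw $\omega_1,\dots,\omega_{l^2}$ independently with the law of $(X_\sigma-a)/(Kl)$, and let
\[
S(u)=\sum_j\omega_ju_j .
\]
Given $\omega$, the sub-blocks are independent, and a sub-block below $u$ is in state $+$ with probability $(1+\sin S(u))/2$.

A block of level $t$ has at most $2W_t$ elements. Moreover, $\bar\Phi_t$ lies between $0$ and the average of the variables $x$ over the leaves, so $\E_\sigma\bar\Phi_t^2\le C_1$.

\medskip\noindent\textbf{Step 3: the values stay apart.} We show that
\begin{equation}\label{eq:gap}
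g_{t+1}\ge\gamma g_t\qquad\text{and}\qquad\kappa_{t+1}\le\kappa_t/2 .
\end{equation}
For $\theta:Q\to\R$ let $\bar\Phi_Q(\theta)=\Phi(\theta)/|Q|$. An up-set of a block of level $t+1$ consists of an up-set of $Q$ together with arbitrary up-sets of the sub-blocks attached to its points. Therefore $\bar\Phi_{t+1}=\bar\Phi_Q(\theta)$, where $\theta(u)$ is the average of $\bar\Phi_t-\kappa_t$ over the $T$ sub-blocks attached to $u$. Given $\omega$, this average has mean $g_t\sin S(u)$ and variance at most $C_1/T\le(\gamma g_t)^2$. Hence
\begin{equation}\label{eq:lln}
\big|\E_\sigma\bar\Phi_{t+1}-g_t\,\E_\sigma\bar\Phi_Q(\sin S)\big|\le\gamma g_t .
\end{equation}

Let $u$ be uniform on $Q$. Every up-set $U$ satisfies $\E[\mathbf 1_U(u)u_j]\ge0$ for all $j$. It follows that
\[
\bar\Phi_Q(S)=\E_u\Big(\sum_j\omega_j^+u_j\Big)^+ ,
\]
the maximum being attained at the up-set $\{\sum_j\omega_j^+u_j>0\}$, which does not depend on the coordinates with $\omega_j\le0$. The variables $\omega_j^+u_j$ are i.i.d.\ and centred, with variance $\varsigma_\sigma^2/(Kl)^2$. Also $|\sin S-S|\le|S|^3/6$ and $\E S(u)^4\le CK^{-4}$. The central limit theorem, with uniform integrability, now gives
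\[
\E_\sigma\bar\Phi_Q(\sin S)=\frac1K\Big(\frac{\varsigma_\sigma}{\sqrt{2\pi}}+o(1)\Big)+O(K^{-3}).
\]
Here $o(1)$ refers to $l\to\infty$ and does not depend on $K$, and the constant in $O(K^{-3})$ is absolute.

By \eqref{eq:differ} we can fix $K$ and $\gamma$ such that, for all large $l$, these two expectations are at most $1/4$ and differ by at least $4\gamma$. Then \eqref{eq:lln} gives $g_{t+1}\ge\gamma g_t$ and $\kappa_{t+1}\le(1/4+\gamma)g_t\le\kappa_t/2$, which is \eqref{eq:gap}.

In particular, $\log T\le C(t+1)\le h_t/4$ when $h_0$ is large. Since $l^2\le h_t/4$, we get
\begin{equation}\label{eq:size}
|Q|T\le e^{h_t/2}.
\end{equation}

\medskip\noindent\textbf{Step 4: the states are hidden.} Suppose that each leaf produces a Poisson count with mean $\ell x$, independently given the weights, where $\ell q\le1/60$. Let $\tau_t$ be the total variation distance between the laws of the counts of a block of level $t$ in its two states. We claim that
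\begin{equation}\label{eq:tau}
\tau_t\le e^{-h_t}.
\end{equation}
For $t=0$, expand $e^{-z}z^j/j!=\sum_{i\ge j}(-1)^{i-j}\binom ijz^i/i!$ at $z=\ell x$. The terms with $i\le q$ have the same mean in both states. Summing the others over $j$ gives
\[
\tau_0\le\sum_{i>q}\frac{(8\ell q^2)^i}{i!}\le\sum_{i>q}(8e\ell q)^i\le e^{-q}.
\]

For the induction step, write the two laws on level $t$ as $(1-\tau_t)\Lambda_0+\tau_t\Lambda_\pm$, with probability measures $\Lambda_0,\Lambda_+,\Lambda_-$. The counts on level $t+1$ can then be generated as follows. Mark each sub-block with probability $\tau_t$, independently of everything else. Use $\Lambda_0$ for the unmarked sub-blocks, and use $\Lambda_\pm$ for the marked ones according to their states.

Given $\omega$, the probability that $Kl$ or fewer specified sub-blocks have specified states is a product of at most $Kl$ factors $(1\pm\sin S(u))/2$. This is a linear combination of functions $\exp(i\sum_jn_j\omega_j)$ with $|n_j|\le Kl$. By Step 1, its mean does not depend on $\sigma$. So the state matters only when more than $Kl$ sub-blocks are marked. Using \eqref{eq:size}, and taking $h_0$ large,
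\[
\tau_{t+1}\le(|Q|T\tau_t)^{Kl+1}\le e^{-Klh_t/2}\le e^{-h_t^{4/3}}=e^{-h_{t+1}} .
\]

\medskip\noindent\textbf{Step 5: the number of levels.} The minimax risk is nonincreasing in $n$, so we may assume that $n\ge N/\log N$. Let $\alpha=n/N\le c_0$. Let $L\ge1$ be the least integer such that
\[
h_0:=(2\log N)^{(3/4)^L}\le\frac1{1000\,\alpha}.
\]
Then $h_L=2\log N$. Either $L=1$, or minimality gives $h_0^{4/3}>1/(1000\alpha)$. In both cases $h_0$ is as large as required, provided that $N$ is large and $c_0$ is small. In the second case we also have $(3/4)^{L-1}\log(2\log N)\ge\frac12\log(1/\alpha)$. With $C_0=\log\gamma/\log(3/4)$, \eqref{eq:gap} yields
\begin{equation}\label{eq:gL}
g_L\ge g_0\gamma^L\ge\frac1C\min\Big\{1,\frac{\log(1/\alpha)}{\log\log N}\Big\}^{C_0}.
\end{equation}
By \eqref{eq:size} and $h_{t+1}\ge2h_t$, we have $W_L\le e^{h_{L-1}}\le N^{1/4}$ for large $N$.

\medskip\noindent\textbf{Step 6: the two hypotheses.} Take $J=\lfloor N/(3W_L)\rfloor\ge\sqrt N$ mutually incomparable blocks of level $L$. Under hypothesis $\sigma$, they are independent and all in state $\sigma$. Together they have $W=JW_L\in[N/4,N/3]$ leaves and at most $2W$ elements. Add isolated elements to bring the total to $N$.

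Write the weights as $\mu-\nu$, where $\mu$ puts mass $x$ on each leaf and $\nu\ge0$ is deterministic. By \eqref{eq:gap}, the total mass of $\nu$ is $W(\beta+\sum_{t<L}\kappa_t)\le CW$. The expected total mass of $\mu$ is at most $CW$ and does not depend on $\sigma$. Add a deterministic mass to $\mu$ at one isolated element, and to $\nu$ at another, so that $\E\|\mu\|_1=\|\nu\|_1=C_2W$ for an absolute constant $C_2\ge1$. This changes $\Phi(\mu-\nu)$ by a known constant. Put
\[
r=\mu/\|\mu\|_1,\qquad s=\nu/(C_2W).
\]

The blocks are i.i.d., and their values and masses per leaf have bounded second moments. By Chebyshev's inequality, $\|\mu\|_1=C_2W(1+O_\PR(J^{-1/2}))$, and by \eqref{eq:str},
\[
\OT_c(r,s)=v_\sigma+O_\PR(J^{-1/2}),\qquad\text{where}\qquad v_+-v_-=2g_L/C_2 .
\]
By \eqref{eq:gL}, $J^{-1/2}=o(g_L)$.

Finally, observe Poisson counts with means $\ell\mu(u)$, where $\ell=2n/(C_2W)\le8\alpha$. Then $\ell q\le16\alpha h_0\le1/60$, as required in Step 4. With probability tending to one the total count is at least $n$, and the counts then yield $n$ independent draws from $r$. By \eqref{eq:tau}, the laws of the counts under the two hypotheses are within total variation distance $J\tau_L\le1/N$.

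No test can therefore distinguish the hypotheses with both error probabilities below $1/2-o(1)$. Hence, under one of them, any estimator of $\OT_c(r,s)$ errs by at least $g_L/(2C_2)$ with probability at least $1/2-o(1)$. Together with \eqref{eq:gL}, this proves the theorem.\qed

\end{document}
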